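\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=29mm]{geometry}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remk}{Remark}

\begin{document}

\title{Commutators of generating pairs in simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected simple algebraic group over an algebraically closed field $k$ and let $g \in G$ be non-central. We determine when $g$ is the commutator of two elements generating a Zariski dense subgroup. If $k$ is not algebraic over a finite field, this happens precisely when $g$ is not a transvection. We also show that the commutator map is flat over the non-central elements, and that its fiber over $g$ is irreducible whenever $g$ is not a transvection. There is no restriction on the type or the characteristic. The proofs rest on a bound for the dimensions of fixed point spaces on flag varieties. As applications, we solve the Zariski dense Deligne--Simpson problem in positive genus, and we find all the commutators of generating pairs in a finite simple group of Lie type whose field is large compared with its rank.
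\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

This paper concerns the equation $[x,y]=g$ in a simple algebraic group, or a finite simple group of Lie type, where $[x,y]=x^{-1}y^{-1}xy$. There is always a solution, by a theorem of Ree \cite{Ree} in the first case, and by the Ore conjecture \cite{LOST} in the second. We ask for which $g$ there is a solution that \emph{generates} the group, where for algebraic groups this means that $\la x,y\ra$ is Zariski dense. In geometric terms, we are asking which local monodromies occur for a cover of an elliptic curve with the given group and a single branch point.

For most elements of a finite simple group, the answer is provided by a theorem of Garion and Shalev.

\begin{theorem*}[\cite{GaS}]
Let $S$ be a finite simple group. As $|S| \to \infty$, almost all elements of $S$ are commutators of generating pairs, and almost all are commutators in $(1+o(1))|S|$ ways.
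\end{theorem*}

This says nothing about any particular element, and it leaves open the problem of identifying the exceptions. The corresponding question on the number of solutions goes back to Shalev (see \cite{Sh}). The rank one groups were handled by McCullough and Wanderley.

\begin{theorem*}[\cite{MW}]
If $q \geqs 13$, then $g \in \SL_2(q)$ is the commutator of a generating pair if and only if $g \ne -1$ and the trace of $g$ is not $2$.
\end{theorem*}

We will extend this description to all simple algebraic groups, and to all groups of Lie type over large enough fields. Throughout, $G$ is a simply connected simple algebraic group of rank $r$ over an algebraically closed field $k$ of characteristic $p \geqs 0$. For $g \in G$, set
\[
\Omega(g) = \{(x,y) \in G \times G \,:\, [x,y]=g\}.
\]
We call $g$ a \emph{transvection} if it acts as a transvection on some irreducible $G$-module. These are the long root elements in types $A_r$ and $C_r$, together with the short root elements in type $B_r$ when $p=2$ (see Lemma \ref{l:trans}). In particular, there are none in type $D_r$ with $r \geqs 4$, nor in the exceptional types.

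We begin with the geometry of $\Omega(g)$.

\begin{theorem}\label{t:fiber}
Let $g \in G$ be non-central.
\begin{itemize}
\item[{\rm (i)}] $\Omega(g)$ has pure dimension $\dim G$. Thus the commutator map is flat over $G \setminus Z(G)$.
\item[{\rm (ii)}] If $g$ is not a transvection, then $\Omega(g)$ is irreducible.
\end{itemize}
\end{theorem}

\begin{remk}
For $G=\SL_n(k)$, part (i) is due to Larsen and Lu \cite{LL}, who count points over finite fields by means of character theory. Point counts have also been used to study the components of character varieties, for generic semisimple classes of ${\rm GL}_n$ in \cite{HLR} and for regular classes of reductive groups in \cite{KNP}. We count points too, but on an auxiliary variety for which only the principal series characters are needed. This is what allows us to treat every class in every characteristic.
\end{remk}

Our main result is the following.

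\begin{theorem}\label{t:main}
Assume that $k$ is not algebraic over a finite field and let $g \in G$. Then the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $g=[x,y]$ for some $x,y \in G$ with $\overline{\la x,y\ra}=G$.
\item[{\rm (ii)}] The pairs generating a dense subgroup of $G$ form a nonempty dense subset of $\Omega(g)$.
\item[{\rm (iii)}] $g$ is neither central nor a transvection.
\end{itemize}
\end{theorem}

The hypothesis on $k$ is needed because otherwise $G$ is locally finite. The Deligne--Simpson problem asks for irreducible representations of a punctured surface group with prescribed conjugacy classes at the punctures. Theorem \ref{t:main} settles the stronger Zariski dense form of this problem in positive genus.

\begin{corol}\label{c:ds}
Assume that $k$ is not algebraic over a finite field. Let $h \geqs 1$ and let $C_1, \ldots, C_t$ be conjugacy classes of $G$. Then exactly one of the following holds:
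\begin{itemize}
\item[{\rm (i)}] There exist $x_j,y_j \in G$ and $z_i \in C_i$, together generating a dense subgroup, such that $[x_1,y_1]\cdots [x_h,y_h]z_1\cdots z_t=1$.
\item[{\rm (ii)}] $h=1$, at most one $C_i$ is non-central, and $C_1\cdots C_t$ consists of a central element or of transvections.
\end{itemize}
\end{corol}

Our strategy comes from work of Burness, Gerhardt and Guralnick \cite{BGG} on topological generation by elements of prescribed classes. Let $M$ be a closed subgroup of $G$, set $X=G/M$ and let $X(g)$ be the variety of fixed points of $g$ on $X$. They use upper bounds on $\dim X(g)$ to show that the tuples lying in a conjugate of $M$ are too few to be dense in a product of conjugacy classes. The variety $\Omega(g)$ is not a product, and it is not evidently irreducible. It turns out that one fixed point estimate gives both the irreducibility and the dimension count. For a parabolic subgroup $P$ and $X=G/P$, define
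\[
X'(g) = \{ aP \in X \,:\, a^{-1}ga \in [P,P]\} \subseteq X(g).
\]

\begin{theorem}\label{t:fix}
Let $P$ be a proper parabolic subgroup of $G$ with Levi factor $L$, and set $X=G/P$ and $d=\dim Z(L)$. If $g \in G$ is non-central, then
\[
\dim X(g) \leqs \dim X - d.
\]
Moreover, $\dim X'(g) \leqs \dim X-d-1$ unless $g$ is a transvection.
\end{theorem}

We now turn to the finite groups. Let $k=\bar{\F}_p$ and let $F$ be a Steinberg endomorphism of $G$. Write $q$ for the common absolute value of the eigenvalues of $F$ on the character group of an $F$-stable maximal torus, so $|G^F|$ is approximately $q^{\dim G}$. The twisted groups, including the Suzuki and Ree groups, are allowed.

\begin{theorem}\label{t:finite}
Suppose $g \in G^F$ is neither central nor a transvection. Then the number of pairs $(x,y) \in G^F \times G^F$ with $[x,y]=g$ is
\[
(1+O(q^{-1/2}))\,|G^F|,
\]
and all but a proportion $O(q^{-1/2})$ of these pairs generate $G^F$. The implied constants depend only on $r$.
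\end{theorem}

By the formula of Frobenius, the first assertion says that $\sum_{\chi \ne 1}\chi(g)/\chi(1) = O(q^{-1/2})$, where the sum is over the nontrivial irreducible characters of $G^F$. For the simple groups we obtain the following classification.

\begin{corol}\label{c:simple}
There is a function $q_0(r)$ with the following property. Let $S=G^F/Z(G^F)$ with $q>q_0(r)$, and let $1 \ne g \in S$. Then $g$ is the commutator of a generating pair of $S$, unless $g$ is a transvection and $S$ is one of
\[
\SL_n(q) \mbox{ with } (n,q-1)=1, \quad \SU_n(q) \mbox{ with } (n,q+1)=1, \quad \Sp_{2n}(q) \mbox{ with $q$ even}.
\]
In these cases, $g$ is not the commutator of a generating pair.
\end{corol}

Note that $\Sp_4(q)$ has two classes of transvections in our sense when $q$ is even. Liebeck and Shalev \cite{LSh} proved that an oriented Fuchsian group of genus at least $2$ maps onto every sufficiently large finite simple group, and observed that this can fail in genus $1$. The next result deals with the genus $1$ groups $\la x,y \mid [x,y]^m=1\ra$ in bounded rank.

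\begin{corol}\label{c:order}
Let $S$ be as in Corollary \ref{c:simple}, and suppose $S$ has an element of order $m \geqs 2$. Then $S$ has a generating pair whose commutator has order $m$, unless $m=2$, $q$ is even and $S$ is $\SL_2(q)$, or $\SL_3(q)$ with $(3,q-1)=1$, or $\SU_3(q)$ with $(3,q+1)=1$.
\end{corol}

\begin{remk}
The results for algebraic groups are complete, but in the finite case we need $q$ to be large in terms of $r$. We do not treat classical groups of unbounded rank over a fixed field, or the alternating groups.
\end{remk}

The paper is arranged as follows. Theorem \ref{t:fix} is proved in Section \ref{s:fix}, and it is applied in Section \ref{s:fiber} to establish Theorem \ref{t:fiber}. Section \ref{s:top} contains the proofs of Theorem \ref{t:main} and Corollary \ref{c:ds}. The finite groups are treated in Section \ref{s:finite}.

\section{Fixed point spaces on flag varieties}\label{s:fix}

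We write $x^y=y^{-1}xy$, so that $[x,y]=g$ if and only if $x^y=xg$.

\subsection{Transvections}

We first collect the facts we need about the exceptional elements.

\begin{lem}\label{l:trans}
Suppose $g \in G$ acts as a transvection on the irreducible module $V$.
\begin{itemize}
\item[{\rm (i)}] Either $G$ has type $A_r$ or $C_r$ and $g$ is a long root element, or $p=2$, $G$ has type $B_r$ and $g$ is a short root element. In particular, $g$ is unipotent and $\dim g^G=2r$.
\item[{\rm (ii)}] If $[x,y]=g$, then $x$ and $y$ have a common eigenvector in $V$.
\end{itemize}
\end{lem}

\begin{proof}
A connected simple irreducible subgroup of ${\rm GL}(V)$ containing a transvection is $\SL(V)$ or $\Sp(V)$ (see \cite{Mc} and \cite[Section 7]{GS}). The isogeny from $G$ onto this group is bijective, and (i) follows. In (ii), the operator $xy-yx=yx(g-1)$ has rank one on $V$. By \cite{Laf,Gur}, two matrices with this property are simultaneously triangularizable.
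\end{proof}

\subsection{Proof of Theorem \ref{t:fix}}

Later we will need the first inequality for semisimple groups. Let us say that an element $c$ of a connected semisimple group $H$ is \emph{fully non-central} if it centralizes no simple factor of $H$. Theorem \ref{t:fix} is a special case of the following result.

\begin{prop}\label{p:fix}
Let $H$ be a connected semisimple group and let $c \in H$ be fully non-central. Let $P$ be a proper parabolic subgroup with Levi factor $L$, and set $X=H/P$ and $d=\dim Z(L)$.
\begin{itemize}
\item[{\rm (i)}] $X(c)$ has codimension at least $d$ in $X$.
\item[{\rm (ii)}] If $H=G$ and $c$ is not a transvection, then $X'(c)$ has codimension at least $d+1$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume $P$ is standard, obtained by deleting a set $I$ of $d$ nodes from the Dynkin diagram. Let $W$ be the Weyl group, with simple reflections $s_i$. For $i \in I$, let $P_i \geqs P$ be the maximal parabolic subgroup with Weyl group $W_i=\la s_j : j \ne i\ra$, and let $\pi_i:X \to X_i=H/P_i$ be the projection. Since $c$ is fully non-central, it acts nontrivially on each $X_i$.

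Let $Y$ be an irreducible closed subvariety of $X(c)$, of codimension $e$ in $X$. In the Chow group of $X$ we have $[Y]=\sum_v a_v[X^v]$ with all $a_v \geqs 0$. Here $X^v$ is the closure of $B^-vP/P$, where $B^-$ is the opposite Borel subgroup, and $v$ runs over the minimal coset representatives of length $e$. Fix $v$ with $a_v>0$. We claim that
\begin{equation}\label{e:image}
\dim \pi_i(X^v) \leqs \dim \pi_i(Y) \quad \mbox{for all $i \in I$.}
\end{equation}
To see this, take very ample classes $\eta$ on $X$ and $\eta_i$ on $X_i$. If $Z \subseteq X$ is closed and irreducible and $0 \leqs m \leqs \dim Z$, then the intersection number $[Z]\cdot (\pi_i^*\eta_i)^m \cdot \eta^{\dim Z-m}$ is non-negative, and it is positive precisely when $m \leqs \dim \pi_i(Z)$. So if it is positive for $X^v$, then it is positive for $Y$. This proves \eqref{e:image}.

The codimension of $\pi_i(X^v)$ in $X_i$ is the minimal length of an element of $vW_i$. Since $\pi_i(Y) \subseteq X_i(c) \ne X_i$, it follows from \eqref{e:image} that $v \notin W_i$. Therefore a reduced expression for $v$ contains $s_i$ for every $i \in I$. This gives $e \geqs d$, which is (i).

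Now let $H=G$ and suppose that $Y \subseteq X'(c)$ and $e=d$. Then $v$ is a product of the $s_i$ with $i \in I$, each occurring once. If $s_i$ is the first factor, then $v \in s_iW_i$, so $\pi_i(X^v)$ is a divisor. By \eqref{e:image}, $D=\pi_i(Y)$ is a prime divisor of $X_i$.

Let $V$ be the irreducible module whose highest weight is the $i$th fundamental weight. Consider the morphism $X_i \to \mathbb{P}(V)$ onto the orbit of the highest weight line. Its image spans $V$, and the pullback of $\mathcal{O}(1)$ generates ${\rm Pic}(X_i) \cong \mathbb{Z}$. As $[P,P]$ fixes a highest weight vector, $c$ acts trivially on every line in the image of $D$.

Suppose the fixed space of $c$ on $V$ has codimension at least $2$. Then two independent linear forms $f_1,f_2$ vanish on $D$. The divisor of each $f_j$ on $X_i$ is effective, contains $D$ and generates the Picard group, so it equals $D$. Hence $f_1/f_2$ is constant on $X_i$, which is absurd. Thus $c$ fixes a hyperplane of $V$ pointwise. Since $c$ is non-central and has determinant $1$ on $V$, it is a transvection. This proves (ii).
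\end{proof}

\section{Fibers of the commutator map}\label{s:fiber}

\subsection{An auxiliary variety}

Let $H$ be a connected semisimple group over $k$, with Borel subgroup $B=TU$ and Weyl group $W$. Let $\tau:B \to T$ be the projection and set $N=\dim U$, so $2N=\dim H-\rank H$. Given $c \in H$ and an automorphism $\sigma$ of the algebraic group $T$, let $Y(c,\sigma)$ be the variety of triples $(x,aB,bB) \in H \times H/B \times H/B$ such that
\[
x^a \in B, \quad (xc)^b \in B, \quad \tau((xc)^b)=\sigma(\tau(x^a)).
\]

\begin{prop}\label{p:aux}
Suppose $c$ is fully non-central.
\begin{itemize}
\item[{\rm (i)}] $\dim Y(c,\sigma) \leqs 2N$.
\item[{\rm (ii)}] If $H=G$ and $c$ is not a transvection, then $Y(c,1)$ has exactly one irreducible component of dimension $2N$.
\end{itemize}
\end{prop}

\begin{proof}
For fixed $\sigma$, the varieties $Y(c,\sigma)$ are the geometric fibers of a morphism of finite type to the Chevalley group scheme over $\mathbb{Z}$ corresponding to $H$. The hypotheses on $c$ define constructible subsets of this scheme (see Lemma \ref{l:trans}(i)), and so do the conclusions. A nonempty constructible subset contains a point with finite residue field, so we may assume $k=\bar{\F}_p$.

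Give $H$ its split structure and let $q$ range over the powers of $p$ with $c \in H(q)$. In this proof the implied constants may depend on $H$ and $c$. By the Lang--Weil estimate \cite{LW}, it suffices to show that $|Y(c,\sigma)(\F_q)|$ is $O(q^{2N})$ in (i), and $(1+o(1))q^{2N}$ in (ii).

\smallskip
\noindent\emph{Step 1. A character formula.}
For $t \in T(q)$ and $x \in H(q)$, let $f_t(x)$ be the number of cosets $aB(q)$ in $H(q)$ with $x^a \in tU$. For $\theta \in \Irr(T(q))$, the character of $H(q)$ induced from the inflation of $\theta$ to $B(q)$ is $R_\theta=\sum_t \theta(t)f_t$. The orthogonality relations for $T(q)$ give
\[
|Y(c,\sigma)(\F_q)| = \sum_{x,t} f_t(x)f_{\sigma(t)}(xc) = \frac{1}{|T(q)|}\sum_{\theta}\sum_{x}\overline{R_{\theta\sigma}(x)}\,R_\theta(xc).
\]
If $\chi,\chi' \in \Irr(H(q))$, then $\sum_x \overline{\chi'(x)}\chi(xc)=\delta_{\chi,\chi'}|H(q)|\chi(c)/\chi(1)$. Therefore
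\begin{equation}\label{e:count}
|Y(c,\sigma)(\F_q)| = \frac{|H(q)|}{|T(q)|}\sum_\theta A(\theta), \qquad
A(\theta)=\sum_{\chi}\la R_{\theta\sigma},\chi\ra\la R_\theta,\chi\ra\frac{\chi(c)}{\chi(1)}.
\end{equation}
Note that $|H(q)|/|T(q)|=(1+o(1))q^{2N}$. Also, $\la R_\theta,R_\theta\ra=|W_\theta|$, where $W_\theta$ is the stabilizer of $\theta$ in $W$. So for each $\theta$, the coefficients $\la R_{\theta\sigma},\chi\ra\la R_\theta,\chi\ra$ have sum at most $|W|$.

\smallskip
\noindent\emph{Step 2. Proof of {\rm (i)}.}
Let $\Lambda$ be the character group of $T$. For $K \leqs W$, let $E(K)$ be the fixed space of $K$ on $\Lambda \otimes \mathbb{Q}$. Since $\Irr(T(q)) \cong \Lambda/(q-1)\Lambda$, the Smith normal form shows that
\begin{equation}\label{e:theta}
\mbox{$K$ fixes $O(q^{\dim E(K)})$ characters of $T(q)$.}
\end{equation}
The pointwise stabilizer of $E(W_\theta)$ in $W$ is the Weyl group $W_L$ of a Levi subgroup $L=L(\theta)$ containing $T$. We have $W_\theta \leqs W_L$ and $\dim E(W_\theta)=\dim Z(L)$.

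Fix one of the finitely many Levi subgroups $L$ containing $T$. Set $d=\dim Z(L)$ and $\Theta_L=\{\theta : L(\theta)=L\}$, so $|\Theta_L|=O(q^d)$ by \eqref{e:theta}. Choose a parabolic subgroup $P$ with Levi factor $L$ and put $X=H/P$. Write $R_L^H$ for Harish-Chandra induction, and $R_\theta^L$ for the analogue of $R_\theta$ in $L(q)$. For $\psi \in \Irr(L(q))$, the formula for an induced character reads
\begin{equation}\label{e:ind}
\frac{R_L^H\psi(c)}{R_L^H\psi(1)} = \frac{1}{|X(\F_q)|}\sum_{aP \in X(c)(\F_q)}\frac{\psi(c_a)}{\psi(1)},
\end{equation}
where $a \in H(q)$ and $c_a$ is the image of $c^a$ in $L(q)$. This is $O(q^{-d})$, by Proposition \ref{p:fix}(i) if $L \ne H$, and trivially if $L=H$.

Let $\theta \in \Theta_L$. Then $R_\theta=R_L^H(R_\theta^L)$, and both $R_\theta$ and $R_\theta^L$ have squared norm $|W_\theta|$. It follows that $R_L^H$ takes the distinct irreducible constituents of $R_\theta^L$ to distinct irreducible characters. Hence $A(\theta)=O(q^{-d})$, and the sum of the $A(\theta)$ over $\Theta_L$ is $O(1)$. In view of \eqref{e:count}, this proves (i).

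\smallskip
\noindent\emph{Step 3. Proof of {\rm (ii)}.}
Now $H=G$ and $\sigma=1$, and we must show that $\sum_\theta A(\theta)=1+o(1)$. The set $\Theta_G$ gives rise to a bounded number of pairs $(\theta,\chi)$ in \eqref{e:count}. The pair of trivial characters contributes $1$. In every other pair $\chi$ is nontrivial, and Gluck's theorem \cite{Gl} gives $\chi(c)/\chi(1)=O(q^{-1/2})$. So $\Theta_G$ contributes $1+o(1)$.

Suppose $L \ne G$. For an arbitrary $\theta$, define
\[
A_L(\theta)=\sum_{\psi \in \Irr(L(q))}\la R_\theta^L,\psi\ra^2\,\frac{R_L^G\psi(c)}{R_L^G\psi(1)}.
\]
By Step 2, we have $A_L(\theta)=O(q^{-d})$ for all $\theta$, and $A_L(\theta)=A(\theta)$ for $\theta \in \Theta_L$. Let
\[
\Theta_L^+=\{\theta \,:\, E(W_\theta \cap W_L)=E(W_L)\} \supseteq \Theta_L.
\]
Then $|\Theta_L^+|=O(q^d)$ by \eqref{e:theta}. If $\theta \in \Theta_L^+ \setminus \Theta_L$, then $E(W_\theta)$ is a proper subspace of $E(W_L)$, so there are only $O(q^{d-1})$ such characters. Therefore
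\[
\sum_{\theta \in \Theta_L}A(\theta)=\sum_{\theta \in \Theta_L^+}A_L(\theta)+O(q^{-1}).
\]

Let $L'$ be the derived subgroup of $L$, and let $\lambda$ be a character of the abelian group $L(q)/L'(q)$. Its restriction to $T(q)$ is $W_L$-invariant, so multiplication by $\lambda$ permutes $\Theta_L^+$. Also $R^L_{\theta\lambda}=\lambda R^L_\theta$. If we replace $\psi$ by $\lambda\psi$ in \eqref{e:ind} and average over $\lambda$, then only the terms with $c_a \in L'(q)$ survive, and these are the terms with $aP \in X'(c)$. By Proposition \ref{p:fix}(ii), the average of $A_L(\theta\lambda)$ over $\lambda$ is therefore $O(q^{-d-1})$. Hence the sum over $\Theta_L^+$ is $O(q^{-1})$, as required.
\end{proof}

The following consequence of part (i) will be used in Section \ref{s:top}.

\begin{cor}\label{c:trdeg}
Let $c \in H$ be fully non-central and let $\varphi$ be an automorphism of the algebraic group $H$. Let $k'$ be an algebraically closed extension of $k$. If $x \in H(k')$ and $xc$ is conjugate to $\varphi(x)$ in $H(k')$, then
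\[
\trdeg_k k(x) \leqs \dim H-\rank H.
\]
\end{cor}

\begin{proof}
After composing with an inner automorphism, we may assume that $\varphi$ preserves $B$ and $T$. Let $\sigma$ be its restriction to $T$ and choose $a$ with $x^a \in B(k')$. Then $xc$ is conjugate to $\varphi(x^a)$, which lies in $B(k')$ and has image $\sigma(\tau(x^a))$ under $\tau$. So $x$ is the first coordinate of a $k'$-point of $Y(c,\sigma)$, and Proposition \ref{p:aux}(i) applies.
\end{proof}

\subsection{Proof of Theorem \ref{t:fiber}}

We now take $H=G$. The first lemma is a standard application of the Gauss decomposition of Ellers and Gordeev.

\begin{lem}\label{l:gauss}
Let $g \in G$ be non-central and let $t \in T$ be regular. Then there exists $(x,y) \in \Omega(g)$ with $x$ conjugate to $t$.
\end{lem}

\begin{proof}
By \cite{CEG}, every non-central element of $G$ has a conjugate in $U^-U$, where $U^-$ is the unipotent radical of the opposite Borel subgroup. So we may assume $g=vu$ with $v \in U^-$ and $u \in U$. Set $x=tv^{-1}$. As $t$ is regular, both $x$ and $xg=tu$ are conjugate to $t$. Hence $xg=x^y$ for some $y \in G$.
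\end{proof}

For $x \in G$, let $\mathcal{B}_x$ be the fixed point space of $x$ on $G/B$. By a theorem of Steinberg and Spaltenstein (see \cite[Chapter 6]{Hum}), we have
\begin{equation}\label{e:bx}
2\dim \mathcal{B}_x=\dim C_G(x)-r.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:fiber}]
The variety $\Omega(g)$ is nonempty by Lemma \ref{l:gauss}. Let $Z$ be an irreducible component. Since $\Omega(g)$ is a fiber of a morphism $G \times G \to G$, we have $\dim Z \geqs \dim G$.

Let $Z_1$ be the closure of the image of $Z$ under $(x,y) \mapsto x$. Choose a dense open subset of $Z_1$ which lies in this image, and on which $\dim C_G(x)$ takes a constant value $m$. The fiber of $\Omega(g)$ over a point $x$ of this subset is a coset $C_G(x)y$, so $\dim Z \leqs \dim Z_1+m$.

Fix such a pair $(x,y)$, and let $D$ be a component of $\mathcal{B}_x$ of maximal dimension. The function $aB \mapsto \tau(x^a)$ takes finitely many values on $\mathcal{B}_x$, so it is constant on $D$. Since $xg=x^y$, the fiber of $Y(g,1)$ over $x$ contains $D \times y^{-1}D$, which has dimension $m-r$ by \eqref{e:bx}. It follows that $Y(g,1)$ has an irreducible closed subvariety $\tilde{Z}$ that projects onto a dense subset of $Z_1$ and satisfies
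\[
\dim \tilde{Z} \geqs \dim Z_1+m-r \geqs \dim Z-r \geqs 2N.
\]
By Proposition \ref{p:aux}(i), equality holds throughout. Thus $\dim Z=\dim G$. A morphism between smooth irreducible varieties is flat wherever its fibers have the expected dimension, so (i) is proved.

Now assume $g$ is not a transvection. By Proposition \ref{p:aux}(ii), $\tilde{Z}$ does not depend on the component $Z$, and hence neither does $Z_1$. Lemma \ref{l:gauss} shows that $Z_1$ contains regular semisimple elements, so they form a dense open subset of $Z_1$. Therefore $m=r$ and $\dim Z_1=\dim G-r$.

As $G$ is simply connected, the centralizer of a regular semisimple element is a maximal torus. So the fiber of $\Omega(g)$ over a general point of $Z_1$ is irreducible of dimension $r$. The general fiber of $Z \to Z_1$ also has dimension $r$, so it is the whole fiber of $\Omega(g)$. Thus any two components agree over a dense open subset of $Z_1$, and they are equal.
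\end{proof}

\section{Topological generation}\label{s:top}

\subsection{The generic pair}

The next proposition is our version of the dimension count in \cite[Section 3.1]{BGG}. It is convenient to carry out the count with transcendence degrees. Here $k$ is any algebraically closed field.

\begin{prop}\label{p:generic}
Suppose $g \in G$ is neither central nor a transvection. Let $(x,y)$ be a generic point of $\Omega(g)$ over $k$, with coordinates in an algebraically closed extension $k'$. Then $\la x,y\ra$ is dense in $G(k')$.
\end{prop}

\begin{proof}
By Lemma \ref{l:gauss}, the morphism $\Omega(g) \to T/W$ sending a pair to the semisimple class of its first entry is dominant. So $x$ is conjugate to a generic point of $T$ over $k$. In particular, $T_x=C_{G(k')}(x)$ is a maximal torus, and
\begin{equation}\label{e:gen}
\mbox{no nontrivial character of $T_x$ takes a value in $k$ at $x$.}
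\end{equation}
Hence $\la x\ra$ is dense in $T_x$. By Theorem \ref{t:fiber} we have $\trdeg_k k(x,y)=\dim G$, and $y$ lies in a coset of $T_x$ that is determined by $x$. Therefore
\begin{equation}\label{e:trdeg}
\trdeg_k k(x) \geqs \dim G-r.
\end{equation}
Let $M$ be the closure of $\la x,y\ra$ and suppose $M \ne G(k')$. We will contradict \eqref{e:trdeg}.

\smallskip
\noindent\emph{Case 1. $M$ is contained in a proper parabolic subgroup.}
Let $P$ be minimal among the parabolic subgroups containing $M$. Let $X$ be the corresponding flag variety of $G$, let $\xi \in X(k')$ be the point with stabilizer $P$, and let $d$ be the dimension of the center of a Levi factor. Since $g=[x,y] \in [P,P]$, the point $\xi$ lies on $X'(g)$. If $k_1$ denotes the algebraic closure of $k(\xi)$ in $k'$, then Theorem \ref{t:fix} gives
\[
\trdeg_k k_1 \leqs \dim X-d-1.
\]

The group $P$ is defined over $k_1$, and so is its quotient $H$ by the solvable radical, which is semisimple of rank $r-d$. We claim that the image of $g$ in $H$ is fully non-central. If not, then the images of $x$ and $y$ commute in some adjoint simple quotient of $H$. The image of $\la x\ra$ is dense in a maximal torus of this quotient, so the image of $y$ lies in the same torus. Then $M$ lies in the preimage of a Borel subgroup of the quotient, contrary to the minimality of $P$.

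Now apply Corollary \ref{c:trdeg} over $k_1$ to the image of $x$ in $H$, with $\varphi=1$. Adding the dimension of the radical, we get $\trdeg_{k_1}k_1(x) \leqs \dim P-(r-d)$. Thus
\[
\trdeg_k k(x) \leqs (\dim X-d-1)+(\dim P-r+d)=\dim G-r-1,
\]
which is the desired contradiction.

\smallskip
\noindent\emph{Case 2. $M$ is contained in no proper parabolic subgroup.}
Here $M^0$ is reductive by the Borel--Tits theorem, and $M$ centralizes no nontrivial torus. Note that $M^0$ contains $T_x$, so it contains $x$ and $g=x^{-1}x^y$.

First we show that $M^0$ is semisimple. Let $\chi$ be a character of $M^0$. Then $\chi(g) \in k$, because the semisimple part of $g$ is conjugate to an element of $T(k)$, and the maximal tori of $M^0$ are maximal in $G(k')$. The character $z \mapsto \chi(z^y)\chi(z)^{-1}$ takes the value $\chi(g)$ at $x$. By \eqref{e:gen} it is trivial on $T_x$, and hence on $M^0$. So $y$ fixes every character of $M^0$, which implies that it centralizes $Z(M^0)^0$. Since $x$ also centralizes this torus, it is trivial.

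Next we show that $g$ is fully non-central in $M^0$. Suppose $g$ centralizes a simple factor $M_1$, and let $\pi:M^0 \to M_1/Z(M_1)$ be the projection. Then $\pi(x^y)=\pi(x)$, so $\pi(t^y)=\pi(t)$ for all $t \in T_x$. Let $T_1=(T_x \cap M_1)^0$. Then $\pi(T_1^y) \ne 1$, so $y$ normalizes $M_1$. It follows that $t^{-1}t^y$ lies in the finite group $Z(M_1)$ for all $t \in T_1$. As $T_1$ is connected, $y$ centralizes $T_1$. So does $x$, and we have a contradiction.

The group $M^0$ is generated by $T_x$ and root subgroups, and $M=M^0N_M(T_x)$. So $M$ is conjugate to a proper subgroup $M_0$ of $G$ defined over $k$. Set $X=G/M_0$ and let $\xi \in X(k')$ be a point with stabilizer $M$. Then $\xi$ lies on $X(g)$, which is a proper subvariety of $X$ because $g$ is non-central. Defining $k_1$ as in Case 1, we have $\trdeg_k k_1 \leqs \dim X-1$.

Now $M$ is defined over $k_1$, so we can choose $y_0 \in M(k_1)$ in the coset $yM^0$. Then $xg=x^y$ is conjugate to $x^{y_0}$ in $M^0$, and Corollary \ref{c:trdeg} yields $\trdeg_{k_1}k_1(x) \leqs \dim M-r$. Once again we deduce that $\trdeg_k k(x) \leqs \dim G-r-1$.
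\end{proof}

\subsection{Proofs of Theorem \ref{t:main} and Corollary \ref{c:ds}}

We will use \cite[Theorem 2]{BGG}, which says the following. Suppose $k$ is not algebraic over a finite field, and $\Omega$ is an irreducible subvariety of $G^t$. If some point of $\Omega$ over an extension field generates a dense subgroup, then the points of $\Omega(k)$ that generate a dense subgroup are dense in $\Omega$.

\begin{proof}[Proof of Theorem \ref{t:main}]
If (iii) holds, then $\Omega(g)$ is irreducible by Theorem \ref{t:fiber}. So (ii) follows from Proposition \ref{p:generic} and the result just quoted. Clearly (ii) implies (i). Finally, let $g=[x,y]$. If $g$ is central, then $\la x,y\ra$ is nilpotent. If $g$ is a transvection, then Lemma \ref{l:trans}(ii) shows that $\la x,y\ra$ is reducible on an irreducible $G$-module. Hence (i) implies (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ds}]
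Let $\mathcal{E}$ be the set of central elements and transvections in $G$. It is closed under inversion, and $\dim \mathcal{E} \leqs 2r<\dim G$ by Lemma \ref{l:trans}(i).

Suppose (ii) holds. For any solution of the equation in (i), we have $[x_1,y_1] \in \mathcal{E}$ and each $z_i$ lies in $\la x_1,y_1\ra Z(G)$. So (i) fails, by Theorem \ref{t:main}.

Now suppose (ii) does not hold. By Theorem \ref{t:main}, it suffices to choose the entries other than $x_1$ and $y_1$ so that $[x_2,y_2]\cdots[x_h,y_h]z_1\cdots z_t \notin \mathcal{E}$. If $h \geqs 2$, this is possible because every non-central element is a commutator. If $h=1$ and at most one $C_i$ is non-central, then $C_1\cdots C_t$ is a single class, which lies outside $\mathcal{E}$ by assumption.

In the remaining case, we may assume $h=1$ and that $C_1$ and $C_2$ are non-central. Theorem \ref{t:fix} with $P=B$, combined with \eqref{e:bx}, gives $\dim C_1 \geqs 2r$. Let $D$ be the closure of $C_1$. If $\dim C_1C_2=\dim C_1$, then the irreducible variety $\overline{C_1C_2}$ equals $Db$ for every $b \in C_2$. In this situation, $D$ is stable under right multiplication by the normal subgroup $\la C_2C_2^{-1}\ra=G$, which is impossible. Hence $\dim C_1\cdots C_t>2r$, and this product is not contained in $\mathcal{E}$.
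\end{proof}

\section{Random generation of finite groups of Lie type}\label{s:finite}

In this section $k=\bar{\F}_p$, and all implied constants depend only on $r$. We pass from algebraic to finite groups by the method of \cite{GLLS}, which we adapt to the varieties $\Omega(g)$.

\subsection{Proof of Theorem \ref{t:finite}}

We may assume that $F$ is a standard Frobenius map, composed with a graph automorphism or an exceptional isogeny if $G^F$ is twisted. We need three known results.

\begin{itemize}
\item[(a)] Let $Y$ be an $F$-stable subset of $G \times G$ belonging to a fixed constructible family over $\mathbb{Z}$. Then $|Y^F|=O(q^{\dim Y})$. If $Y$ is also closed and irreducible, then $|Y^F|=(1+O(q^{-1/2}))q^{\dim Y}$.

This is the Lang--Weil estimate \cite{LW}. The uniform version for all Steinberg endomorphisms follows from the trace formula (see \cite[Section 11]{DL} for the Suzuki and Ree cases), Deligne's bounds on weights \cite{De} and the bounds on Betti numbers in \cite{Ka}.

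\item[(b)] Let $\bar{G}$ be the adjoint group. There is a constructible family $\mathcal{H}$ over $\mathbb{Z}$ of proper closed subgroups of $\bar{G}$ with the following property. If a finite subgroup $\Gamma$ lies in no member of $\mathcal{H}$, then $(\bar{G}^{F_0})' \leqs \Gamma \leqs \bar{G}^{F_0}$ for some Steinberg endomorphism $F_0$, and $(\bar{G}^{F_0})'$ is simple.

This is due to Larsen and Pink \cite[Theorems 0.5 and 0.6]{LP}. By adding the subgroups of bounded order to $\mathcal{H}$, we may assume that the parameter $q_1$ of $F_0$ exceeds $3$.

\item[(c)] In the setting of (b), if $F$ fixes $(\bar{G}^{F_0})'$ pointwise, then $F$ is a power of $F_0$ (see \cite[Lemma 2.5.7]{GLS}).
\end{itemize}

Let $g \in G^F$ be neither central nor a transvection, and write $\Omega=\Omega(g)$ and $n=\dim G$. By Theorem \ref{t:fiber}, $\Omega$ is irreducible of dimension $n$. It is $F$-stable and it is a fiber of the commutator map, so (a) gives
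\[
|\Omega^F|=(1+O(q^{-1/2}))q^n=(1+O(q^{-1/2}))|G^F|.
\]
It remains to show that only $O(q^{n-1/2})$ pairs in $\Omega^F$ fail to generate $G^F$. We may assume that $q$ is large, so $G^F$ is quasisimple.

Let $\Omega_1$ be the set of pairs in $\Omega$ whose image in $\bar{G}$ lies in a member of $\mathcal{H}$. This set is constructible, and by Proposition \ref{p:generic} it does not contain the generic point of $\Omega$. So $\dim \Omega_1<n$. It has at most three distinct preimages under the powers of $F$, and their intersection is $F$-stable with the same fixed points. Hence $|\Omega_1^F|=O(q^{n-1})$ by (a).

Let $\mu:\Omega \to T/W$ be the dominant morphism in the proof of Proposition \ref{p:generic}. Let $\Omega_2$ be the set of points at which the fiber of $\mu$ has local dimension greater than $n-r$. This is a proper closed $F$-stable subset, so $|\Omega_2^F|=O(q^{n-1})$. Applying (a) once more, each fiber of $\mu$ contains $O(q^{n-r})$ points of $\Omega^F \setminus \Omega_2$.

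Now suppose $(x,y) \in \Omega^F \setminus (\Omega_1 \cup \Omega_2)$ does not generate $G^F$, and let $\Gamma$ be the image of $\la x,y\ra$ in $\bar{G}$. By (b) and (c), we have $(\bar{G}^{F_0})' \leqs \Gamma \leqs \bar{G}^{F_0}$, where $F=F_0^m$. If $m=1$, then $\la x,y\ra Z(G^F)=G^F$, and so $\la x,y\ra=G^F$ because $G^F$ is perfect. Therefore $m \geqs 2$ and $q_1 \leqs q^{1/2}$.

For each value of $q_1$, there are boundedly many possibilities for $F_0$ up to conjugacy, and $O(q_1^r)$ semisimple classes of $\bar{G}$ meet $\bar{G}^{F_0}$. Summing over the powers $q_1 \leqs q^{1/2}$ of $\sqrt{p}$, we find that there are $O(q^{r/2})$ possibilities for $\mu(x,y)$. So the total number of non-generating pairs in $\Omega^F$ is
\[
O(q^{n-1})+O(q^{r/2}\cdot q^{n-r})=O(q^{n-1/2}).
\]
Theorem \ref{t:finite} is now proved. \qed

\subsection{The simple groups}

\begin{proof}[Proof of Corollary \ref{c:simple}]
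Choose $q_0(r)$ so that $G^F$ is quasisimple and Theorem \ref{t:finite} provides a generating pair whenever $q>q_0(r)$. If $g$ has a lift to $G^F$ that is not a transvection, then $g$ is the commutator of a generating pair of $S$.

Transvections are unipotent, so at most one lift of $g$ is a transvection. We may therefore assume that $Z(G^F)=1$ and that $g$ is a transvection. The Suzuki groups contain no transvections, since $F$ interchanges the two classes of root elements. So Lemma \ref{l:trans}(i) shows that $S$ is one of the listed groups.

Conversely, suppose $g=[x,y]$ in one of these cases, and let $V$ be a module on which $g$ is a transvection. Then $\la x,y\ra$ is reducible on $V$ by Lemma \ref{l:trans}(ii). But $V$ is a twist of the natural module by an automorphism of $S$, so $S$ acts irreducibly. Hence $\la x,y\ra \ne S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:order}]
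By Corollary \ref{c:simple}, we may assume that $S$ is one of the groups listed there and that every element of order $m$ is a transvection. In particular, $m=p$.

If $p$ is odd, then $S=\SL_n(q)$ or $\SU_n(q)$ with $n \geqs 3$. Here a unipotent element with Jordan form $[J_3,J_1^{n-3}]$ has order $p$ and is not a transvection, so this case does not arise.

If $p=2$ and the natural module has dimension at least $4$, then $S$ contains an involution that is not a transvection, namely a product of two suitable commuting transvections. For $\Sp_4(q)$, take the product of a long and a short root element that commute. This leaves the groups in the statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGG} T.C. Burness, S. Gerhardt and R.M. Guralnick, \emph{Topological generation of exceptional algebraic groups}, Adv. Math. \textbf{369} (2020).

\bibitem{CEG} V. Chernousov, E.W. Ellers and N. Gordeev, \emph{Gauss decomposition with prescribed semisimple part: short proof}, J. Algebra \textbf{229} (2000), 314--332.

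\bibitem{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976), 103--161.

\bibitem{GaS} S. Garion and A. Shalev, \emph{Commutator maps, measure preservation, and $T$-systems}, Trans. Amer. Math. Soc. \textbf{361} (2009), 4631--4651.

\bibitem{Gl} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra \textbf{174} (1995), 229--266.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{Gur} R.M. Guralnick, \emph{A note on pairs of matrices with rank one commutator}, Linear Multilinear Algebra \textbf{8} (1979), 97--99.

\bibitem{GLLS} R.M. Guralnick, M.W. Liebeck, F. L\"ubeck and A. Shalev, \emph{Zero-one generation laws for finite simple groups}, Proc. Amer. Math. Soc. \textbf{147} (2019), 2331--2347.

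\bibitem{GS} R.M. Guralnick and J. Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003), 519--571.

\bibitem{HLR} T. Hausel, E. Letellier and F. Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties II}, Adv. Math. \textbf{234} (2013), 85--128.

\bibitem{Hum} J.E. Humphreys, \emph{Conjugacy classes in semisimple algebraic groups}, Amer. Math. Soc., 1995.

\bibitem{KNP} M. Kamgarpour, G. Nam and A. Pusk\'as, \emph{Arithmetic geometry of character varieties with regular monodromy}, preprint, 2022.

\bibitem{Ka} N.M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{Laf} T.J. Laffey, \emph{Simultaneous triangularization of matrices -- low rank cases and the nonderogatory case}, Linear Multilinear Algebra \textbf{6} (1978), 269--305.

\bibitem{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

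\bibitem{LL} M. Larsen and Z. Lu, \emph{Flatness of the commutator map over ${\rm SL}_n$}, Int. Math. Res. Not. IMRN (2021).

\bibitem{LP} M.J. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

\bibitem{LOST} M.W. Liebeck, E.A. O'Brien, A. Shalev and P.H. Tiep, \emph{The Ore conjecture}, J. Eur. Math. Soc. \textbf{12} (2010), 939--1008.

\bibitem{LSh} M.W. Liebeck and A. Shalev, \emph{Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. \textbf{159} (2005), 317--367.

\bibitem{MW} D. McCullough and M. Wanderley, \emph{Writing elements of ${\rm PSL}(2,q)$ as commutators}, Comm. Algebra \textbf{39} (2011), 1234--1241.

\bibitem{Mc} J. McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. \textbf{18} (1967), 364--368.

\bibitem{Ree} R. Ree, \emph{Commutators in semi-simple algebraic groups}, Proc. Amer. Math. Soc. \textbf{15} (1964), 457--460.

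\bibitem{Sh} A. Shalev, \emph{Commutators, words, conjugacy classes and character methods}, Turkish J. Math. \textbf{31} (2007), suppl., 131--148.

\end{thebibliography}

\end{document}
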